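\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}

\title{The incidental parameter problem in nonlinear panel models with feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n$ independent units be observed for $T$ periods. The outcomes of unit $i$ depend on a common parameter $\theta$, on an incidental parameter $\alpha_i$ and on regressors that may react, in an unknown way, to $\alpha_i$ and to past outcomes. In general, $\theta$ is then not identified for any fixed $T$, while bias corrections of fixed order need $T$ to grow as a power of $n$. For analytic models with a compact parameter set and informative units, we construct an estimator such that
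\[
\|\hat\theta-\theta\|_{L_2}\lesssim \frac1{\sqrt{nT}}+e^{-cT},
\]
without assuming stationarity or mixing. It yields valid confidence intervals as soon as $T\ge C\log n$. For logit, probit and all other analytic binary choice models with feedback, we prove a minimax lower bound of the same form and show that asymptotically efficient estimation is possible if and only if $T/\log n\to\infty$. The estimator is a sequential version of the Taylor expansion estimator of Koltchinskii and Li.
\end{abstract}

\section{Introduction}

Let $(X_{it},Y_{it})$, $t=1,\dots,T$, be the observations on unit $i=1,\dots,n$, the units being independent. Suppose that the law of $Y_{it}$, given $X_{it}$ and the past of the unit, is known up to a parameter $\eta_i=(\theta,\alpha_i)$. The main example is the binary choice model
\begin{equation}\label{binary}
\PP\{Y_{it}=1\mid X_{it},\ (X_{is},Y_{is})_{s<t}\}=F(\langle X_{it},\theta\rangle+\alpha_i).
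\end{equation}
The law of $X_{it}$ given the past is unknown. It may depend on $i$, $t$, $\alpha_i$ and all earlier outcomes. Such regressors are called predetermined, and their dependence on outcomes is called feedback. The problem is to find how long the panel must be for $\theta$ to be estimated at the rate $(nT)^{-1/2}$, and how long it must be for efficient estimation.

The difficulty goes back to Neyman and Scott \cite{NS}. The maximum likelihood estimator has a bias of order $1/T$, which does not average out over the units. Two approaches to this bias have been developed.

The first looks for moment conditions that are free of $\alpha_i$ for fixed $T$. They exist in special models \cite{Cha,Bon}. The lack of results for nonlinear models with feedback was pointed out by Arellano and Honor\'e \cite{AH}. Bonhomme, Dano and Graham \cite{BDG} showed that, with one binary predetermined regressor, point identification of $\theta$ fails for every $T$, even in the logit model. Their numerical examples suggest that the identified set is nevertheless small.

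The second approach lets $T$ grow and removes terms from the expansion of the bias in powers of $1/T$. First order corrections require $n=o(T^3)$; see \cite{HN} for independent observations and \cite{HK,FV} for dynamic models under stationarity and mixing. Projected scores \cite{WL}, the split-panel jackknife \cite{DJ} and higher order Neyman orthogonality \cite{BJW} remove a fixed number of terms, so that $T$ still has to exceed a power of $n$. Corrections of unbounded order were proposed in \cite{DW} for strictly exogenous regressors. For average effects, exponential rates in $T$ appear in \cite{CFHN,BDPW}. We know of no estimator of $\theta$ with exponentially small bias under feedback, and of no bound on how large $T$ must be.

In this paper we show that the critical length is $\log n$. The starting point is an idea of Koltchinskii and Li \cite{KL}. To estimate $f(\eta)$, they expand $f$ around a pilot estimator $a$ and put \emph{independent} estimators into the different slots of each multilinear term:
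\begin{equation}\label{KL}
\sum_{k=0}^m\frac1{k!}f^{(k)}(a)[\hat\eta^{(k)}_1-a,\dots,\hat\eta^{(k)}_k-a].
\end{equation}
If these estimators are unbiased, then only the Taylor remainder contributes to the bias, and the analysis needs nothing beyond moment bounds. Products of independent estimators were also used for scalar functions in \cite{Gan,CCS}. Expansions of growing order for independent data are studied in \cite{CK}.

Under feedback there are no independent subsamples and no unbiased estimators of $\eta$. We therefore fill the slots one at a time, in chronological order. Each slot receives the score of a new block of data, viewed as a function of the parameter. This operation preserves the expected value of the series at the true parameter exactly. We show that it also contracts the nonconstant part of the series. After $O(\log n)$ blocks the series is practically a number, and this number is the estimator.

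Throughout, $|\cdot|$ is the Euclidean norm of a vector or the operator norm of a matrix, and $\langle u,v\rangle=\sum_ju_jv_j$. For a real matrix $A$, not necessarily symmetric, $A\succeq\kappa$ means that $\langle Av,v\rangle\ge\kappa|v|^2$ for all real $v$. A prime on a function denotes its gradient or Jacobian. Positive constants $c,C$ may change from line to line and depend only on the constants in the assumptions. The relations $\lesssim,\asymp$ are understood up to such constants.

Section \ref{main} describes the estimator and states the general results. Section \ref{choice} applies them to model \eqref{binary} and states the lower bounds. The upper bounds are proved in Sections \ref{upper} and \ref{panels}, and the lower bounds in Section \ref{lower}.

\section{Main results}\label{main}

We begin with one unit. Let $\K\subset\R^p$ be a compact convex set, let $\eta\in\K$, and for some $\rho>0$ put
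\[
U:=\{z\in\mathbb C^p:\ \max_j|z_j-x_j|<\rho\ \text{for some }x\in\K\}.
\]
Let $(\F_t)$ be a filtration and write $\E_t:=\E(\cdot\mid\F_t)$. At time $t$ we observe an $\F_t$-measurable holomorphic function $g_t:U\to\mathbb C^p$ that is real at real points. It may be the conditional score or any other estimating function.

\begin{assumption}\label{A1}
There are known constants $B,\kappa>0$ such that, for all $t\le T$,
\begin{itemize}
\item[(a)] $\E_{t-1}g_t(\eta)=0$;
\item[(b)] $\E_{t-1}\sup_{U}|g_t|^4\le B^4$;
\item[(c)] $\langle \E_{t-1}g_t(z),\eta-z\rangle\ge\kappa|z-\eta|^2$ for all $z\in U\cap\R^p$.
\end{itemize}
\end{assumption}

Let $f$ be bounded and holomorphic in $U$ and real at real points. The estimator of $f(\eta)$ depends on integers $q,L,N\ge1$ with $q(2L+N)\le T$, and on constants $r,\gamma>0$. Divide time into blocks of length $q$.

The first $L$ blocks provide a pilot. Let $\Pi$ be the projection onto $\K$. In a block that starts after time $t$, compute
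\begin{equation}\label{SA}
z_j:=\Pi\Bigl(z_{j-1}+\frac{g_{t+j}(z_{j-1})}{\kappa j}\Bigr),\qquad j=1,\dots,q,
\end{equation}
starting from a fixed $z_0\in\K$. Let $a$ be the projection onto $\K$ of the coordinatewise median of the $L$ resulting values $z_q$.

For $k=1,\dots,N+L$, let $\bar g_k(z)$ be the average of $g_t(z)$ over block number $L+k$. Consider a power series $R(w)=\sum_{m\ge0}R^{[m]}[w,\dots,w]$ in $w\in\R^p$, where $R^{[m]}$ are symmetric $m$-linear forms. Define the vector of series $DR$ by opening one slot of each form:
\[
\langle DR(w),v\rangle:=\sum_{m\ge1}R^{[m]}[v,w,\dots,w].
\]
Set $R_0:=0$ and, for $k=1,\dots,N+L$,
\begin{equation}\label{flow}
R_k(w):=R_{k-1}(w)+\frac\gamma r\bigl\langle DR_{k-1}(w),\bar g_k(a+rw)\bigr\rangle+\frac{I(k\le N)}{N}f(a+rw).
\end{equation}
The estimator $\hat f$ is the number $R_{N+L}(0)$, truncated at the levels $\pm e^{L/32}\sup_U|f|$.

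To see the relation to \eqref{KL}, suppose that $\bar g_k(z)=\hat\eta_k-z$ and $\gamma=N=1$. Then step $k\ge2$ puts $(\hat\eta_k-a)/r$ into one slot of every nonconstant form, and $R_{m+1}(0)$ is an estimator of type \eqref{KL}. In general, $f$ is fed in over $N$ steps to keep the variance small, and the last $L$ blocks serve only to remove the bias.

\begin{theorem}\label{T1}
There exist constants $r,\gamma,q_0$ with the following property. If Assumption \ref{A1} holds, $q\ge q_0$ and $\sup_U|f|\le1$, then
\[
\hat f-f(\eta)=M_f+\Delta_f,
\]
where $M_f$ is linear in $f$ and
\[
\E_{qL}M_f=0,\qquad \|M_f\|_{L_4}\le\frac C{\sqrt{qN}},\qquad\|\Delta_f\|_{L_2}\le Ce^{-cL}.
\]
\end{theorem}

These values of $r,\gamma,q_0$ are fixed from now on. For normal approximation and for efficiency we need two further conditions.

\begin{assumption}\label{A2}
For all $t\le T$, $\E_{t-1}g_t(\eta)g_t(\eta)^\top\succeq\kappa$.
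\end{assumption}

\begin{assumption}\label{A3}
Let $\omega$ be a fixed function with $\omega(q)\to0$ as $q\to\infty$. There is a nonrandom symmetric matrix $H$ with spectrum in $[\kappa,1/\kappa]$ such that, whenever $t+q\le T$,
\[
\Bigl\|\,\Bigl|\frac1q\sum_{s=t+1}^{t+q}g_s'(\eta)+H\Bigr|\,\Bigr\|_{L_2}\le\omega(q),\qquad
\Bigl|\frac1q\sum_{s=t+1}^{t+q}\E g_s(\eta)g_s(\eta)^\top-H\Bigr|\le\omega(q).
\]
\end{assumption}

For conditional scores, Assumption \ref{A3} is a law of large numbers for the observed information, and $H$ is the Fisher information per period.

\begin{proposition}\label{P1}
Let the conditions of Theorem \ref{T1} hold.

(i) Under Assumption \ref{A2}, $\ \|M_f\|_{L_2}\ge c\,(|f'(\eta)|-Ce^{-cL})/\sqrt{q(N+L)}$.

(ii) Under Assumption \ref{A3}, $\ qN\,\E M_f^2-\langle H^{-1}f'(\eta),f'(\eta)\rangle\to0$ as $q,L,N\to\infty$, uniformly over the models and functions considered.
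\end{proposition}

Now let $n$ independent units satisfy Assumption \ref{A1} with the same constants and with parameters $\eta_i=(\theta,\alpha_i)\in\K$. The $\alpha_i$ are nonrandom and may be vectors. Let $\hat f_i$ be the estimator computed from unit $i$, and let $\hat\theta_i$ be obtained by taking for $f$ the coordinates of $\theta$. Limits below are along arbitrary sequences of such models.

\begin{theorem}\label{T2}
Let $T\ge3q_0$, $q:=q_0$, $L=N:=\lfloor T/(3q_0)\rfloor$ and $\hat\theta:=n^{-1}\sum_i\hat\theta_i$.

(i) For all $n\ge1$ and all $f$ with $\sup_U|f|\le1$,
\[
\bigl\||\hat\theta-\theta|\bigr\|_{L_2}+\Bigl\|\frac1n\sum_{i=1}^n\bigl(\hat f_i-f(\eta_i)\bigr)\Bigr\|_{L_2}\le C\Bigl(\frac1{\sqrt{nT}}+e^{-cT}\Bigr).
\]

(ii) Suppose that Assumption \ref{A2} also holds, that $n\to\infty$, and that $T\ge C_0\log n$ for a sufficiently large constant $C_0$. Then, for every unit vector $u$,
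\[
\frac{n\langle\hat\theta-\theta,u\rangle}{\bigl(\sum_i\langle\hat\theta_i-\hat\theta,u\rangle^2\bigr)^{1/2}}\overset{d}{\to}N(0,1).
\]
\end{theorem}

Suppose next that unit $i$ satisfies Assumption \ref{A3} with a matrix $H_i$. Put $J(H):=((H^{-1})_{\theta\theta})^{-1}$ and $J_i:=J(H_i)$. For conditional scores, $T\sum_iJ_i$ is, to first order, the Fisher information for $\theta$ when the $\alpha_i$ are unknown and the feedback is held fixed. Accordingly, we call an estimator $\tilde\theta$ \emph{efficient} if
\begin{equation}\label{eff}
\Bigl(T\sum_{i=1}^nJ_i\Bigr)^{1/2}(\tilde\theta-\theta)\overset d\to N(0,I).
\end{equation}
Let $a_i$ be the pilot of unit $i$. Let $\hat H_i$ be the Frobenius projection of $-q^{-1}\sum_{t\le q}g_{it}'(a_i)$ onto the set of symmetric matrices with spectrum in $[\kappa,1/\kappa]$. Put $W_i:=J(\hat H_i)$.

\begin{theorem}\label{T3}
Suppose that Assumptions \ref{A1} and \ref{A3} hold, $n\to\infty$ and $T/\log n\to\infty$. With $\ell:=\log(nT)$, take $q:=\lceil(T/\ell)^{1/3}\rceil$, $L:=\lceil q\ell\rceil$ and $N:=\lfloor T/q\rfloor-2L$. Then
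\[
\tilde\theta:=\Bigl(\sum_iW_i\Bigr)^{-1}\sum_iW_i\hat\theta_i
\]
is efficient.
\end{theorem}

\begin{remark}
In linear models, bias caused by feedback is removed by forward deviations \cite{AB} or by predictable decorrelating weights \cite{DMST}. Recursion \eqref{flow} can be viewed as doing this for all powers of $z-a$ at once. It produces the factor $H^{-1}$ without estimating it, by the same mechanism as averaged stochastic approximation \cite{PJ}.
\end{remark}

\section{Binary choice models with feedback}\label{choice}

Consider model \eqref{binary}, where $F$ is a real analytic distribution function on $\R$ with $F'>0$. Logit and probit are examples. Let the regressors be bounded, let $\tilde X_t:=(X_t,1)$, and let $\F_t$ be generated by the observations on the unit up to time $t$. The conditional score is
\[
g_t(z)=\tilde X_t\,\frac{F'}{F(1-F)}\bigl(\langle\tilde X_t,z\rangle\bigr)\,\bigl(Y_t-F(\langle\tilde X_t,z\rangle)\bigr).
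\]
For small $\rho$, it is holomorphic and bounded in $U$, and $\E_{t-1}g_t(\eta)=0$. Since $F'$ and $F(1-F)$ are bounded away from zero on compact sets, for real $z\in U$ we have
\[
\langle\E_{t-1}g_t(z),\eta-z\rangle\ge c\,\E_{t-1}\langle\tilde X_t,z-\eta\rangle^2,\qquad
\E_{t-1}\langle g_t(\eta),v\rangle^2\ge c\,\E_{t-1}\langle\tilde X_t,v\rangle^2.
\]
Thus Assumptions \ref{A1} and \ref{A2} hold if $\E_{t-1}\tilde X_t\tilde X_t^\top\succeq c$. More generally, it is enough that $\E_t\sum_{j=1}^h\tilde X_{t+j}\tilde X_{t+j}^\top\succeq c$ for a fixed $h$, because $h$ consecutive dates can be treated as one period. This covers lagged outcomes among the regressors. The functionals $f$ in Theorem \ref{T2} include the effects $F(\langle x_1,\theta\rangle+\alpha)-F(\langle x_0,\theta\rangle+\alpha)$.

For the lower bounds, one binary regressor suffices. Let $\K=\Theta\times\mathcal A$ be a product of compact intervals of positive length. Let $\mathcal P_{n,T}$ be the set of all models \eqref{binary} with $\eta_i\in\K$, $X_{it}\in\{0,1\}$ and
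\begin{equation}\label{overlap}
1/4\le\PP\{X_{it}=1\mid\F_{i,t-1}\}\le3/4.
\end{equation}
They satisfy Assumptions \ref{A1} and \ref{A2}. Constants now depend only on $F$ and $\K$.

\begin{theorem}\label{T4}
For all $n,T\ge1$,
\[
c\Bigl(\frac1{\sqrt{nT}}+e^{-CT}\Bigr)\le\inf_{\hat\theta}\sup_{P\in\mathcal P_{n,T}}\|\hat\theta-\theta\|_{L_2(P)}\le C\Bigl(\frac1{\sqrt{nT}}+e^{-cT}\Bigr).
\]
In particular, as $n\to\infty$, the rate $(nT)^{-1/2}$ is attainable if $T\ge C\log n$ and is not attainable if $T\le c\log n$.
\end{theorem}

In the setting of \cite{BDG}, $\alpha$ is random. The identified set of a law of $(X_t,Y_t)_{t\le T}$ consists of all $\theta$ that generate this law together with some distribution of $\alpha$ and some feedback. We restrict $(\theta,\alpha)$ to $\K$ and impose \eqref{overlap} conditionally on $\alpha$.

\begin{corollary}\label{C1}
The supremum of the diameters of the identified sets lies between $e^{-CT}$ and $Ce^{-cT}$.
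\end{corollary}

Let $\mathcal P^*_{n,T}$ consist of the models in $\mathcal P_{n,T}$ that satisfy Assumption \ref{A3} with $\omega(q)=C_1q^{-1/2}$. Here $C_1$ and $1/\kappa$ are sufficiently large constants.

\begin{theorem}\label{T5}
Let $n\to\infty$ and $T=T_n\to\infty$. There is an estimator that is efficient along every sequence of models in $\mathcal P^*_{n,T}$ if and only if $T/\log n\to\infty$.
\end{theorem}

The necessity comes from the fact that feedback can make a stretch of order $\log n$ at the end of the panel completely uninformative about local changes of $\theta$. Hence the loss of the last blocks in \eqref{flow} cannot be avoided.

\begin{remark}
We do not determine the exact constant in the exponent. The lower bounds rely on feedback: with strictly exogenous regressors, particular models can be easier, and the logit model admits $\sqrt n$-consistent estimation for $T=2$ \cite{Cha}. The upper bounds do not cover unbounded incidental parameters or units whose regressors never vary.
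\end{remark}

\section{Upper bounds: further details and proofs}\label{upper}

We work in the Drury--Arveson space \cite{Arv}, with real coefficients. This is the Hilbert space $\HH$ of power series $R(w)=\sum_\nu R_\nu w^\nu$ in $p$ variables, with inner product $(\cdot,\cdot)$ and norm given by
\[
\|R\|^2:=\sum_\nu\frac{\nu!}{|\nu|!}R_\nu^2.
\]
Write $R^\circ:=R-R(0)$ for the orthogonal projection onto the series with no constant term.

\begin{lemma}\label{L1}
(i) For $R\in\HH$, $\ \sum_j\|D_jR\|^2=\|R^\circ\|^2$.

(ii) Let $G(w)=\sum_\nu G_\nu w^\nu$ with $G_\nu\in\R^p$, and put $\|G\|_1:=\sum_\nu|G_\nu|$. Then $\|\langle DR,G\rangle\|\le\|G\|_1\|R^\circ\|$.

(iii) If $G(w)=-Aw$ with $A\succeq\kappa$, then $(R^\circ,\langle DR,G\rangle)\le-\kappa\|R^\circ\|^2$.

(iv) For $|w|\le1/2$, the values at $w$ of $R^\circ$, $R'$, $DR$ and $(DR)'$ are bounded by $C\|R^\circ\|$. Moreover, $|DR(w)-R'(w)|\le C|w|\,\|R^\circ\|$.
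\end{lemma}

\begin{proof}
Let $S_j$ be multiplication by $w_j$. Monomials are orthogonal, and $\|S_jw^\nu\|^2/\|w^\nu\|^2=(\nu_j+1)/(|\nu|+1)$, so $S_j$ is a contraction. By definition, $D_j1=0$ and $D_jw^\nu=(\nu_j/|\nu|)w^{\nu-e_j}$. Checking on monomials gives $D_j=S_j^*$ and $\sum_jS_jD_jR=R^\circ$. Taking the inner product of the last identity with $R$ proves (i).

We have $\langle DR,G\rangle=\sum_\nu S^\nu\sum_jG_{\nu j}D_jR$. So (ii) follows from (i) and the Cauchy--Schwarz inequality.

In (iii), the left-hand side equals $-\sum_{j,l}A_{jl}(D_lR,D_jR)$. The Gram matrix $((D_lR,D_jR))_{l,j}$ is positive semidefinite and has trace $\|R^\circ\|^2$, which gives the bound.

Finally, the Cauchy--Schwarz inequality and the multinomial theorem give $|R(w)|\le\|R\|(1-|w|^2)^{-1/2}$ for complex $w$ with $|w|<1$. Apply this to $R^\circ$ and to $D_jR$, and use Cauchy's estimates in the ball of radius $3/4$. Since $DR(0)=R'(0)$, this proves (iv).
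\end{proof}

We also use Cauchy's estimates in $U$. If $h$ is holomorphic in $U$ and $|h|\le b$, then its Taylor coefficients at any point of $\K$ satisfy $|h_\nu|\le b\rho^{-|\nu|}$. In particular, $h$ and $h'$ are $Cb$-Lipschitz on $\K$. For $r\le\rho/2$,
\begin{equation}\label{cauchy}
\sum_\nu|h_\nu|r^{|\nu|}\le2^pb,\qquad\sum_{|\nu|\ge2}|h_\nu|r^{|\nu|}\le Cbr^2.
\end{equation}
By \eqref{cauchy} and Lemma \ref{L1}(ii), recursion \eqref{flow} is well defined in $\HH$.

The next lemma combines the standard bound for stochastic approximation with the median trick.

\begin{lemma}\label{L2}
The event $\Omega:=\{|a-\eta|\le2B\sqrt p/(\kappa\sqrt q)\}$ belongs to $\F_{qL}$, and $\PP(\Omega^c)\le e^{-L/8}$.
\end{lemma}

\begin{proof}
For the iterates \eqref{SA}, put $d_j:=\E_t|z_j-\eta|^2$. The projection is a contraction, so Assumption \ref{A1} gives
\[
d_j\le(1-2/j)d_{j-1}+B^2/(\kappa j)^2.
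\]
By induction, $d_j\le B^2/(\kappa^2j)$ for $j\ge1$. Thus, conditionally on the past, each block gives $|z_q-\eta|\le2B/(\kappa\sqrt q)$ with probability at least $3/4$. By the Azuma--Hoeffding inequality, more than half of the blocks do so with probability at least $1-e^{-L/8}$. In that case each coordinate of the median is within $2B/(\kappa\sqrt q)$ of the corresponding coordinate of $\eta$.
\end{proof}

Put $\G_k:=\F_{q(L+k)}$ and $w_*:=(\eta-a)/r$. The main step is the following contraction property.

\begin{lemma}\label{L3}
One can choose $r,q_0$ and $\gamma\le\kappa$ so that, for some constant $\lambda<1$ and all $q\ge q_0$, we have $|w_*|\le1/2$ on $\Omega$ and
\begin{equation}\label{contr}
\bigl\|\,I_\Omega\|R_k^\circ\|\,\bigr\|_{L_4}\le\frac CN\lambda^{(k-N)_+},\qquad k\le N+L.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_k(w):=r^{-1}\bar g_k(a+rw)$ and $m(z):=\E(\bar g_k(z)\mid\G_{k-1})$. The function $m$ is holomorphic and bounded by $B$ in $U$, and $m(\eta)=0$. Letting $z\to\eta$ in Assumption \ref{A1}(c) gives $-m'(\eta)\succeq\kappa$. Since $a$ is $\G_{k-1}$-measurable,
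\[
\E(G_k(w)\mid\G_{k-1})=m'(\eta)w+Q(w),
\]
where $Q$ consists of $m(a)/r$, of $(m'(a)-m'(\eta))w$ and of the terms of degree at least two. By Cauchy's estimates,
\[
\|Q\|_1\le C\bigl(r+|a-\eta|/r\bigr).
\]
Choose first $r\le\rho/2$ small and then $q_0$ large, so that $\|Q\|_1\le\kappa/2$ and $|w_*|\le1/2$ on $\Omega$.

Write $R:=R_{k-1}$ and $V:=\langle DR,G_k\rangle$. If $R^\circ=0$, then $V=0$. Otherwise, put $\xi:=(R^\circ,V)/\|R^\circ\|^2$ and $\Lambda:=\|G_k\|_1$. By Lemma \ref{L1}(ii) and (iii),
\[
|\xi|\le\Lambda,\qquad\E(\xi\mid\G_{k-1})\le-\kappa/2\quad\text{on }\Omega.
\]
By \eqref{cauchy} and Assumption \ref{A1}(b), $\E(\Lambda^4\mid\G_{k-1})\le C$. Moreover,
\[
\frac{\|R^\circ+\gamma V\|^4}{\|R^\circ\|^4}\le(1+2\gamma\xi+\gamma^2\Lambda^2)^2\le1+4\gamma\xi+6\gamma^2\Lambda^2+4\gamma^3\Lambda^3+\gamma^4\Lambda^4.
\]
On $\Omega$, the conditional expectation of the right-hand side is at most $1-2\kappa\gamma+C\gamma^2$. For small $\gamma$, this is at most $1-\kappa\gamma=:\lambda^4$.

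Removing the constant term does not increase the norm, and $\|f(a+r\,\cdot)\|\le2^p$ by \eqref{cauchy}. Hence the left-hand side $x_k$ of \eqref{contr} satisfies
\[
x_0=0,\qquad x_k\le\lambda x_{k-1}+2^pI(k\le N)/N,
\]
and \eqref{contr} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $v_k:=(\gamma/r)DR_k(w_*)$ on $\Omega$ and $v_k:=0$ off $\Omega$. This vector is $\G_k$-measurable and linear in $f$. By Lemma \ref{L1}(iv) and \eqref{contr},
\begin{equation}\label{vk}
\bigl\||v_k|\bigr\|_{L_4}\le C\lambda^{(k-N)_+}/N.
\end{equation}
Define
\[
M_f:=\sum_{k=1}^{N+L}\langle v_{k-1},\bar g_k(\eta)\rangle.
\]
The summands are martingale differences, so $\E_{qL}M_f=0$. Burkholder's inequality within a block gives $\E(|\bar g_k(\eta)|^4\mid\G_{k-1})\le C/q^2$. Applying it again across blocks, together with Minkowski's inequality, we get
\[
\|M_f\|_{L_4}^2\le\frac Cq\sum_k\bigl\||v_{k-1}|\bigr\|_{L_4}^2\le\frac C{qN}.
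\]

Evaluating \eqref{flow} at $w_*$ and summing over $k$ shows that $R_{N+L}(w_*)=f(\eta)+M_f$ on $\Omega$. Thus, on $\Omega$,
\[
Z:=R_{N+L}(0)=f(\eta)+M_f-R^\circ_{N+L}(w_*).
\]
By Lemma \ref{L1}(iv) and \eqref{contr}, the last term, multiplied by $I_\Omega$, has $L_4$-norm at most $C\lambda^L$. In particular, $\|I_\Omega Z\|_{L_4}\le C$.

It remains to account for the truncation and for $\Omega^c$. By homogeneity, we may assume $\sup_U|f|=1$. Then $|\hat f-Z|\le e^{-L/32}Z^2$, so $\|I_\Omega(\hat f-Z)\|_{L_2}\le Ce^{-L/32}$. Off $\Omega$, we have $M_f=0$, and Lemma \ref{L2} gives
\[
\|I_{\Omega^c}(\hat f-f(\eta))\|_{L_2}\le2e^{L/32}e^{-L/16}.
\]
These three bounds show that $\|\Delta_f\|_{L_2}\le Ce^{-cL}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
On $\Omega$, let $s_k:=r^{-1}R_k'(w_*)$ and $U_k:=\gamma r^{-2}(DR_k)'(w_*)$. Off $\Omega$, set both equal to zero. Differentiating \eqref{flow} at $w_*$ gives
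\begin{equation}\label{grad}
s_k=s_{k-1}+\bar g_k'(\eta)^\top v_{k-1}+U_{k-1}^\top\bar g_k(\eta)+I_\Omega\frac{I(k\le N)}Nf'(\eta).
\end{equation}
By Lemmas \ref{L1}(iv) and \ref{L2},
\begin{equation}\label{aux}
|s_k|+|U_k|\le CI_\Omega\|R_k^\circ\|,\qquad|v_k-\gamma s_k|\le Cq^{-1/2}I_\Omega\|R_k^\circ\|.
\end{equation}

(i) Sum \eqref{grad} over $k$ and take expectations. The terms containing $U_{k-1}$ have mean zero, and $\E|s_{N+L}|\le C\lambda^L$. Also $\E(|\bar g_k'(\eta)|\mid\G_{k-1})\le C$. Hence
\[
|f'(\eta)|-Ce^{-cL}\le C\sum_k\E|v_{k-1}|\le C\sqrt{N+L}\Bigl(\sum_k\E|v_{k-1}|^2\Bigr)^{1/2}.
\]
On the other hand, Assumption \ref{A2} gives $\E M_f^2\ge(\kappa/q)\sum_k\E|v_{k-1}|^2$. The claim follows.

(ii) Put $h:=H^{-1}f'(\eta)$ and $y_k:=N\gamma s_k-I_\Omega h$. For $k\le N$, identity \eqref{grad} takes the form $y_k=(I-\gamma H)y_{k-1}+\gamma Ne_k$, where
\[
e_k:=(\bar g_k'(\eta)+H)^\top v_{k-1}-H(v_{k-1}-\gamma s_{k-1})+U_{k-1}^\top\bar g_k(\eta).
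\]
Let $\varepsilon_q:=\omega(q)+q^{-1/2}$. By the Cauchy--Schwarz inequality, \eqref{contr}, \eqref{vk} and \eqref{aux}, we have $N\E|e_k|\le C\varepsilon_q$. Since $\gamma\le\kappa$, we have $|I-\gamma H|\le1-\gamma\kappa$. Therefore, using \eqref{aux} once more,
\[
\E|Nv_k-h|\le C\bigl((1-\gamma\kappa)^k+\varepsilon_q+e^{-L/8}\bigr),\qquad k\le N.
\]
The variables $Nv_k-h$ are bounded in $L_4$, and $\E\zeta^2\le(\E|\zeta|)^{2/3}(\E\zeta^4)^{1/3}$ for any $\zeta$. It follows that $N^{-1}\sum_{k\le N}\E|Nv_{k-1}-h|^2\to0$.

Now let $M^*:=N^{-1}\sum_{k\le N}\langle h,\bar g_k(\eta)\rangle$. By orthogonality of martingale differences and \eqref{vk},
\[
qN\,\E(M_f-M^*)^2\le\frac CN\sum_{k\le N}\E|Nv_{k-1}-h|^2+CN\sum_{k>N}\E|v_{k-1}|^2\to0.
\]
Finally, $qN\,\E(M^*)^2=\langle Hh,h\rangle+O(\omega(q))$ by Assumption \ref{A3}, and $\langle Hh,h\rangle=\langle H^{-1}f'(\eta),f'(\eta)\rangle$.
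\end{proof}

\begin{remark}
Theorem \ref{T1} remains true if the terms of degree greater than $L$ are discarded after each step of \eqref{flow}. This is an orthogonal projection, so \eqref{contr} is unaffected. A discarded part $Q_k$ satisfies $|Q_k(w_*)|\le2^{-L}\|Q_k\|$ on $\Omega$, and the proof of Lemma \ref{L3} gives $\sum_k\|I_\Omega\|Q_k\|\|_{L_4}\le C$. So this version of the estimator has to store only $\binom{L+p}{p}$ coefficients.
\end{remark}

\section{Proofs of the upper bounds for panels}\label{panels}

Applying Theorem \ref{T1} to the coordinates of $\theta$, we write $\hat\theta_i-\theta=M_i+\Delta_i$. The vectors $M_i$ are independent and centered. By linearity, $\langle M_i,u\rangle$ is the variable $M_f$ for the function $f(\theta,\alpha)=\langle\theta,u\rangle$.

\begin{proof}[Proof of Theorem \ref{T2}]
Here $qN\asymp L\asymp T$. Hence
\[
\Bigl\|\,\Bigl|\sum_iM_i\Bigr|\,\Bigr\|_{L_2}\le C\sqrt{n/T},\qquad\Bigl\|\,\Bigl|\sum_i\Delta_i\Bigr|\,\Bigr\|_{L_2}\le Cne^{-cT}.
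\]
The same bounds hold for general $f$, which proves (i).

For (ii), put $\zeta_i:=\langle M_i,u\rangle$. For large $n$, Theorem \ref{T1} and Proposition \ref{P1}(i) give $\E\zeta_i^2\asymp1/T$ and $\E\zeta_i^4\le C/T^2$. Thus $\sigma_n^2:=\sum_i\E\zeta_i^2\asymp n/T$. By Lyapunov's theorem, $\sum_i\zeta_i/\sigma_n\overset d\to N(0,1)$. By Chebyshev's inequality, $\sum_i\zeta_i^2/\sigma_n^2\to1$ in probability.

If $C_0$ is large, then $\sqrt{nT}e^{-cT}\to0$. Consequently, $\sum_i\Delta_i=o_P(\sigma_n)$, $\sum_i|\Delta_i|^2=o_P(\sigma_n^2)$ and $n|\hat\theta-\theta|^2=O_P(1/T)=o_P(\sigma_n^2)$. So the numerator of the statistic is $\sum_i\zeta_i+o_P(\sigma_n)$, and its denominator is $\sigma_n(1+o_P(1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We have $T/\ell\to\infty$. Therefore $q,L,N\to\infty$, $qN/T\to1$ and $\sqrt{nT}e^{-cL}\to0$.

By Lemma \ref{L2}, Cauchy's estimates and Assumption \ref{A3}, $\hat H_i-H_i\to0$ in probability, uniformly in $i$. The map $J$ is Lipschitz on the set of symmetric matrices with spectrum in $[\kappa,1/\kappa]$, and its values there have spectrum in the same interval. Hence $\max_i\||W_i-J_i|\|_{L_4}\to0$. Write
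\[
\sum_iW_i(\hat\theta_i-\theta)=\sum_iJ_iM_i+\sum_i(W_i-J_i)M_i+\sum_iW_i\Delta_i.
\]
The last sum is $o_P(\sqrt{n/T})$. The matrix $W_i$ is $\F_{i,qL}$-measurable, so the terms of the middle sum are independent and centered. Their second moments are $o(1/T)$ uniformly in $i$, so this sum is also $o_P(\sqrt{n/T})$.

By Proposition \ref{P1}(ii), $T\,\E M_iM_i^\top-J_i^{-1}\to0$ uniformly in $i$. The covariance of the first sum is therefore $T^{-1}\sum_iJ_i+o(n/T)$, and Lyapunov's condition holds by the $L_4$-bound of Theorem \ref{T1}. Since $n^{-1}\sum_i(W_i-J_i)\to0$ in probability, \eqref{eff} follows.
\end{proof}

\section{Lower bounds}\label{lower}

The lower bounds rest on a quantitative form of the non-identification result of \cite{BDG}, under the same linear independence condition.

Consider a unit with a hidden type $j\in\{1,2,3\}$, drawn from a probability vector $\pi$. Given the type, the past and $X_t=x$, the outcome $Y_t$ equals one with probability $p_{xj}$. Thus $p_0,p_1\in(0,1)^3$. Let $\mathbf 1:=(1,1,1)$. In this section, primes label a second model and do not denote derivatives.

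\begin{lemma}\label{L4}
Suppose that $\mathbf 1,p_0,p_1$ are linearly independent. Then there is $D\ge2$, depending only on $p_0,p_1$, with the following property. Let $L\ge1$, let $\pi,\pi'$ be probability vectors and let $p_0',p_1'\in(0,1)^3$. Assume that
\[
\max\bigl(|\pi'-\pi|,|p_0'-p_0|,|p_1'-p_1|\bigr)\le\delta,\qquad\beta:=\frac{D^L\delta}{\min_j\pi_j}\le\frac14.
\]
Then there are feedback probabilities $\PP\{X_t=1\mid j,\text{past}\}\in[\frac12-\beta,\frac12+\beta]$ for which the law of $(X_t,Y_t)_{t\le L}$ under $(\pi',p')$ equals its law under $(\pi,p)$ with independent fair coins as regressors.
\end{lemma}

\begin{proof}
For an observed history $h$, let $w(h)\in\R^3$ be the vector of joint probabilities of $h$ and the three types under $(\pi,p)$ with fair coins. We construct vectors $w'(h)$ such that $\langle w'(h),\mathbf 1\rangle=\langle w(h),\mathbf 1\rangle$, starting from $w'(\emptyset):=\pi'$.

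If $D$ is large, then $\delta$ is so small that the matrix with rows $\mathbf 1,p_0',p_1'$ has an inverse bounded in terms of $p_0,p_1$. Given $w=w(h)$ and $w'=w'(h)$, let $d=d(h)\in\R^3$ solve
\[
\langle d,\mathbf 1\rangle=0,\qquad\langle w'/2+d,p_0'\rangle=\langle w/2,p_0\rangle,\qquad\langle w'/2-d,p_1'\rangle=\langle w/2,p_1\rangle.
\]
With coordinatewise products, set
\[
w'(h,x,1):=\bigl(w'/2+(-1)^xd\bigr)p_x',\qquad w'(h,x,0):=\bigl(w'/2+(-1)^xd\bigr)(\mathbf 1-p_x').
\]
The three equations imply that $w'(h,x,y)$ and $w(h,x,y)$ have the same sum of coordinates for all $x,y$.

Let $\epsilon_t$ be the maximum of $|w'(h)-w(h)|$ over histories of length $t$. Here and below, $K_1,\dots,K_4$ depend only on $p_0,p_1$. For such histories,
\[
|d(h)|\le K_1(\epsilon_t+\delta),\qquad\epsilon_{t+1}\le\epsilon_t/2+\max_h|d(h)|+\delta.
\]
Hence $\epsilon_t+|d(h)|\le K_2K_3^t\delta$. On the other hand, $w_j(h)\ge K_4^{-t}\pi_j$. Take $D\ge\max(2K_2,K_3K_4)$. Then, for $t<L$,
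\[
\epsilon_t+|d(h)|\le\tfrac12\beta\min_jw_j(h).
\]
It follows that $w_j'(h)\ge w_j(h)/2>0$ and $|d_j(h)|/w_j'(h)\le\beta$. The feedback rule
\[
\PP\{X_{t+1}=1\mid j,h\}:=\frac12-\frac{d_j(h)}{w_j'(h)}
\]
therefore has the required range, and it generates the joint probabilities $w'$.
\end{proof}

Fix $\theta_0\ne0$ in the interior of $\Theta$. The functions $1$, $F(\cdot)$ and $F(\theta_0+\cdot)$ are linearly independent on every interval. Indeed, by analyticity a linear relation would hold on all of $\R$. Taking limits at $\pm\infty$ would then give $F(\theta_0+\cdot)=F(\cdot)$, which is impossible. Hence every open subinterval of $\mathcal A$ contains points $\alpha^1,\alpha^2,\alpha^3$ for which $p_{xj}:=F(\theta_0x+\alpha^j)$ satisfies the hypothesis of Lemma \ref{L4}.

Below, the types of the units are i.i.d.\ and uniform. Given the types, all the models constructed belong to $\mathcal P_{n,T}$.

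\begin{proof}[Proof of Theorem \ref{T4} and Corollary \ref{C1}]
Apply Lemma \ref{L4} with $L=T$, uniform $\pi'=\pi$ and $p'_{xj}:=F(\theta'x+\alpha^j)$. It shows that every $\theta'$ with $|\theta'-\theta_0|\le cD^{-T}$ generates the same law of the observations as $\theta_0$. This gives the lower bound in the corollary. Since the maximal risk dominates the risk averaged over the types, it also gives the term $e^{-CT}$ in the theorem.

For the term $(nT)^{-1/2}$, use fair coins and fixed $\alpha_i$, and compare $\theta_0$ with $\theta_0+c(nT)^{-1/2}$. The Kullback--Leibler divergence between the two laws is bounded by a constant, so the two-point method applies \cite[Chapter 2]{Tsy}.

Both upper bounds are trivial for $T<3q_0$. For $T\ge3q_0$, the upper bound in the theorem is Theorem \ref{T2}(i). Also, $|\E\hat\theta_1-\theta|\le Ce^{-cT}$ conditionally on $\alpha$, by Theorem \ref{T1}. Since $\E\hat\theta_1$ depends only on the law of the observations, the upper bound in the corollary follows.
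\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
Sufficiency is Theorem \ref{T3}. For necessity, pass to a subsequence along which $T\le K\log n$. Constants may now depend on $K$, except for $C_1$.

Choose $\alpha^1,\alpha^2,\alpha^3$ in an interval so short that the ratio of the likelihoods of any two types, over at most $T$ periods with fair coins, is at least $n^{-1/8}$. This is possible because the logarithm of this ratio is bounded by $T$ times a fixed multiple of the length of the interval. Let $D$ be given by Lemma \ref{L4}, and put
\[
L:=\min\Bigl(\Bigl\lfloor\frac{\log n}{8\log D}\Bigr\rfloor,\Bigl\lfloor\frac T2\Bigr\rfloor\Bigr),\qquad\Delta:=\frac1{\sqrt{nT}}.
\]
Then $D^L\le n^{1/8}$, and $L/T\ge c_0>0$ for large $n$.

Let $H^j$ be the Fisher information of one period at $(\theta_0,\alpha^j)$ with a fair coin as regressor. Put
\[
J^j:=J(H^j),\qquad\bar J:=\frac13\sum_jJ^j,\qquad b_j:=H^j_{\theta\alpha}/H^j_{\alpha\alpha}.
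\]
The quadratic form $H^j$ takes the value $J^j$ at the vector $(1,-b_j)$.

We compare two laws of the sample. Under $P$, type $j$ has parameter $(\theta_0,\alpha^j)$ and all regressors are fair coins. Under $P'$, type $j$ has parameter $(\theta_0+\Delta,\alpha^j-b_j\Delta)$ and the regressors are fair coins during the first $T-L$ periods.

To define $P'$ in the remaining periods, fix a history of the first $T-L$ periods. Let $\pi,\pi'$ be the corresponding posterior distributions of the type under $P$ and $P'$. Then $\min_j\pi_j\ge n^{-1/8}/3$ and $|\pi'-\pi|\le CT\Delta$. For large $n$, Lemma \ref{L4} applies with
\[
\beta\le Cn^{1/4}T\Delta\le n^{-1/5}.
\]
We use the feedback rule that it provides. The last $L$ periods then have the same conditional law, given the first $T-L$, under $P$ and $P'$.

Given the types, both models belong to $\mathcal P^*_{n,T}$ for large $n$. To see this, take for $H_i$ the information matrix at $\eta_i$ with a fair coin. The conditional means of minus the Jacobian of the score and of $g_{it}g_{it}^\top$ at $\eta_i$ differ from $H_i$ by $O(n^{-1/5})$. This is $O(q^{-1/2})$ for all $q\le T$. The remaining fluctuations are averages of bounded martingale differences. The constants in these bounds depend only on $F$ and $\K$.

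The last $L$ periods contribute nothing to the Kullback--Leibler divergence, and revealing the types can only increase the contribution of the first $T-L$. Hence
\begin{equation}\label{KLup}
\mathrm{KL}(P'\|P)\le n(T-L)\Bigl(\frac{\bar J\Delta^2}2+O(\Delta^3)\Bigr)\le(1-c_0)\frac{\bar J}2+o(1).
\end{equation}

Suppose now that $\tilde\theta$ satisfies \eqref{eff} along every sequence of models in $\mathcal P^*_{n,T}$. Then the convergence is uniform over the configurations of types. Moreover, $n^{-1}\sum_iJ_i\to\bar J$ in probability under both laws. Therefore $\sqrt{nT}(\tilde\theta-\theta_0)$ converges in distribution to $N(0,1/\bar J)$ under $P$ and to $N(1,1/\bar J)$ under $P'$. By the data processing inequality and the joint weak lower semicontinuity of the divergence,
\[
\liminf_{n\to\infty}\mathrm{KL}(P'\|P)\ge\mathrm{KL}\bigl(N(1,1/\bar J)\,\|\,N(0,1/\bar J)\bigr)=\bar J/2.
\]
This contradicts \eqref{KLup}.
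\end{proof}

\end{document}
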